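\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\e{\varepsilon}
\newcommand{\Diff}{\mathrm{Diff}^{\omega}_{\infty}(\T^d,\mu)}
\newcommand{\one}{\mathbf 1}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title{The absolutely continuous spectra of real-analytic\\ diffeomorphisms of the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which unitary operators with absolutely continuous spectrum are Koopman operators of volume-preserving real-analytic diffeomorphisms of $\T^d$, $d\ge4$. They are exactly those that are equivalent to their inverse and whose spectrum is the whole circle. Both conditions are necessary for every measure-preserving transformation, so analyticity imposes no restriction. The diffeomorphisms are entire, minimal and uniquely ergodic, and they are limits of conjugates of translations. For $d\ge3$ we also show that the absolutely continuous part of the spectrum can be prescribed subject to symmetry alone.
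\end{abstract}

\tableofcontents

\section{Introduction}

How much of abstract ergodic theory survives when the transformation has to be a volume-preserving diffeomorphism? The main source of examples for this question is the approximation by conjugation (AbC) method of Anosov and Katok \cite{AK}. It produces a diffeomorphism as a limit of maps $H_nR_{\alpha_n}H_n^{-1}$, where $R_{\alpha_n}$ is a periodic rotation and $H_n^{-1}H_{n+1}$ commutes with $R_{\alpha_n}$. The conjugations create the desired property. The number $\alpha_{n+1}$ is chosen last and forces convergence. See \cite{FK} for a survey.

In the real-analytic category the complex domains of the approximations tend to shrink from one step to the next. Banerjee and Kunde \cite{BK} avoided this on tori by composing shears with entire profiles. Among other things they realized toral translations in a non-standard way, which refuted a conjecture of Kolmogorov \cite{Kol} on the discrete spectra of analytic systems. Berger \cite{Be} later developed an analytic AbC method on the sphere, the disc and the annulus.

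It is now known that some systems of zero entropy have no smooth model at all \cite{O2}. Kolmogorov's coarser question remains: which \emph{spectra} occur for analytic systems? The goal of this article is to answer it for absolutely continuous spectra.

Throughout, $\T=\R/\Z$, and $\lambda$ and $\mu$ are the Lebesgue measures on $\T$ and $\T^d$. We write $\Diff$ for the group of $\mu$-preserving diffeomorphisms homotopic to the identity which extend, together with their inverses, holomorphically to $\C^d/\Z^d$. The Koopman operator $U_Tf=f\circ T$ is considered on the space $L^2_0$ of functions of mean zero.

The method of \cite{BK} has already been used to control spectral invariants.

\begin{theorem}[\cite{BK2}]
There is an area-preserving real-analytic diffeomorphism $T$ of $\T^2$ whose maximal spectral type is disjoint from its convolutions and for which $T\times T$ has homogeneous spectrum of multiplicity two.
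\end{theorem}

On the absolutely continuous side, analytic flows with Lebesgue spectrum of infinite multiplicity were obtained in \cite{FFK}. The closest earlier result is the recent solution of Banach's problem in the smooth category.

\begin{theorem}[\cite{O1}]
There is a volume-preserving $C^\infty$ diffeomorphism of $\T^3$ with simple Lebesgue spectrum.
\end{theorem}

The absolutely continuous part of a unitary operator is classified by its \emph{multiplicity function} $m:\T\to\{0,1,\dots,\infty\}$, defined $\lambda$-almost everywhere. We call a set \emph{essentially dense} if it meets every arc in positive measure. We prove the following classification.

\begin{maintheorem}\label{thmA}
Let $d\ge4$, and let $V$ be a unitary operator on a nonzero separable Hilbert space, with purely absolutely continuous spectrum and multiplicity function $m$. The following are equivalent.
\begin{enumerate}
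\item $V$ is equivalent to the Koopman operator of an automorphism of a Lebesgue space.
\item $V$ is equivalent to the Koopman operator of a minimal and uniquely ergodic $T\in\Diff$.
\item $m(-\omega)=m(\omega)$ almost everywhere, and $\{m\ge1\}$ is essentially dense.
\end{enumerate}
\end{maintheorem}

The third condition says that $V$ is equivalent to $V^{-1}$ and that its spectrum is the whole circle. The set $\{m\ge1\}$ is otherwise an arbitrary measurable set. It may have empty interior, and its measure in short arcs may be as small as we like. If a singular part is allowed, only symmetry remains.

\begin{maintheorem}\label{thmB}
Let $d\ge3$, and let $m:\T\to\{0,1,\dots,\infty\}$ be measurable and even. There is a minimal, uniquely ergodic and weakly mixing $T\in\Diff$ such that the absolutely continuous part of $U_T$ has multiplicity function $m$. If $m\ge1$ almost everywhere, then $T$ can be chosen with no singular part.
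\end{maintheorem}

In both theorems the diffeomorphisms obtained are dense in the closure of the set of entire conjugates of translations. In particular they exist arbitrarily close to every translation.

Special choices of $m$ give analytic answers to several questions discussed in the surveys \cite{Da,KL}. There are analytic diffeomorphisms with Lebesgue spectrum of any finite multiplicity, with any prescribed nonempty set of spectral multiplicities, and with an absolutely continuous spectral type that is not Lebesgue. Also, the measures of a spectral sequence need not all have full support, which answers a question of Katok.

We take the following ideas from \cite{O1}: the approximations are integrable twist maps, one passes from a twist to the next by a slow drift analysed by stationary phase, functions are cut into coloured packets, and spectral densities are normalized by a small correction. Slow drifts in alternating directions also underlie Fayad's analytic mixing flows \cite{Fa}, and entire shears are used as in \cite{BK}.

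Three further ingredients are needed. In Section \ref{sec:abc} we construct an entire passage after which the relevant Fourier modes are pairwise non-parallel. In Section \ref{sec:sep} we use this to separate the spectra of finitely many functions by one random choice. That argument is modelled on the construction of sets with prescribed projections \cite{Fal}. Section \ref{sec:move} treats the main difficulty of Theorem \ref{thmA}, which is to move spectral mass into an arbitrary essentially dense set by a perturbation that is small in the analytic topology. We switch the twist off on one mode at a time, move the resulting eigenvalues to density points of the set, and switch the twist on again. Only this step needs $d\ge4$.

\section{Preliminaries}

We fix $d\ge3$ and write $e(t)=\exp(2\pi it)$. The norm of a function is its $L^2$ norm unless indicated otherwise. The norm of a measure is its total variation.

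\subsection{The topology of entire diffeomorphisms}

Let $\mathcal E$ be the group of $\mu$-preserving diffeomorphisms of $\T^d$ that extend to biholomorphisms of $\C^d/\Z^d$. We give it the topology of locally uniform convergence of maps and inverses. It is a completely metrizable topological group, and convergence in $\mathcal E$ implies strong convergence of Koopman operators. It contains $GL(d,\Z)$ and all shears with trigonometric polynomial profiles.

A \emph{coordinate system} always means one given by an element of $\mathcal E$. Convergence may be checked in any fixed coordinate system. We denote by $\mathcal A\subset\Diff$ the closure of the set of $\mathcal E$-conjugates of translations.

\subsection{Some spectral theory}

The spectral measure of $f$ is defined by $\langle U_T^tf,f\rangle=\int e(t\omega)\,d\sigma_f(\omega)$. Its density, when it exists, is denoted by $\rho_f$. The spectral projection of a set $E\subset\T$ is $\Pi_E$. Primes, as in $\sigma'_f$, $\rho'_f$ and $\Pi'_E$, refer to a transformation $T'$. The measure $\sigma_{\bar f}$ is the reflection of $\sigma_f$, and the spectral theorem gives
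\begin{equation}\label{eq:TV}
\|\sigma_f-\sigma_g\|\le(\|f\|+\|g\|)\,\|f-g\| .
\end{equation}
We also use Fej\'er's lemma: for $\rho\in L^1(\T)$ and $P\in L^\infty(\T)$,
\begin{equation}\label{eq:fejer}
\int\rho(\omega)P(Q\omega)\,d\omega\longrightarrow\int\rho\,\int P\qquad\text{as the integer }Q\to\infty .
\end{equation}

\subsection{Twist maps and their modes}

Write points as $(x,w)\in\T\times\T^{d-1}$. A \emph{twist} is a map
\[
(x,w)\mapsto(x,\ w+\alpha+\psi(x)v),
\]
where $\alpha\in\R^{d-1}$, the \emph{direction} $v\in\R^{d-1}$ is nonzero, and the \emph{profile} $\psi$ is a nonzero real trigonometric polynomial of mean zero. We call $T\in\mathcal E$ \emph{integrable} if in some coordinate system it is a twist with rational $\alpha$ and $v$. The coordinate system is part of the data.

For a \emph{mode} $n\in\Z^{d-1}$, let $\mathcal H_n$ be the space of functions $F(x)e(n\cdot w)$ with $F\in L^2(\T)$. The twist acts on $\mathcal H_n$ as multiplication by $e(\omega_n(x))$, where
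\[
\omega_n(x)=n\cdot\alpha+(n\cdot v)\psi(x).
\]
So the spectral measure of $F(x)e(n\cdot w)$ is the image of $|F|^2dx$ under $\omega_n$. The mode is \emph{active} if $n\cdot v\ne0$, and then this measure is absolutely continuous. Translations and dilations act continuously on $L^1(\R)$. Hence, \emph{for a function carried by finitely many active modes, the spectral density depends continuously in $L^1$ on $(\alpha,v)$.} We use this whenever we perturb $\alpha$ or $v$.

Functions are \emph{disjointly carried} if they are carried by pairwise disjoint finite sets of active modes. A \emph{separated family} is a finite family of nonzero functions $\phi_c=F_c(x)e(n_c\cdot w)$ in active modes, such that $F_cF_{c'}=0$ whenever $c\ne c'$ and $n_c=\pm n_{c'}$. In both cases the cyclic subspaces are mutually orthogonal, so spectral measures add.

\begin{lemma}\label{lem:correct}
Let $\phi_1,\dots,\phi_r$ be disjointly carried, and let $\rho_1,\dots,\rho_r\ge0$ be integrable. There are disjointly carried $\phi_i'$ with spectral densities $\rho_i$ such that
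\[
\|\phi_i'-\phi_i\|^2\le\|\rho_i-\rho_{\phi_i}\|_1 .
\]
If $\rho_i=\rho_{\phi_i}$ on $E_i=\{\rho_{\phi_i}>0\}$, then $\Pi_{E_i}\phi'_i=\phi_i$.
\end{lemma}

\begin{proof}
If $|n\cdot v|$ is large, then $\omega_n$ maps some interval diffeomorphically onto an interval of length one. So $\mathcal H_n$ contains a vector of any prescribed spectral density. Apply the spectral multiplier $\one_{E_i}\sqrt{\rho_i/\rho_{\phi_i}}$ to $\phi_i$, and add a vector of density $\rho_i\one_{\T\setminus E_i}$ from a mode not used so far. The squared distance to $\phi_i$ is $\int(\sqrt{\rho_i}-\sqrt{\rho_{\phi_i}})^2\le\|\rho_i-\rho_{\phi_i}\|_1$.
\end{proof}

After a linear change of $w=(y,z)\in\T\times\T^{d-2}$ and a rescaling of the profile, an integrable map takes the form
\begin{equation}\label{eq:adapted}
T(x,y,z)=(x,\ y+\alpha_1,\ z+\alpha_2+\psi(x)v),\qquad v\in\Z^{d-2}\setminus\{0\}.
\end{equation}
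We call such coordinates \emph{adapted}. Any rational hyperplane containing the direction can serve as the $z$-space. In adapted coordinates modes are written $(l,\kappa)\in\Z\times\Z^{d-2}$, and we call $\kappa$ the \emph{$z$-part}. A \emph{monomial} is a nonzero multiple of a character in the current coordinates.

\section{An analytic AbC method for twist maps}\label{sec:abc}

\subsection{Construction of the conjugation map}

The frequency of the mode $2n$ is always twice that of $n$. The purpose of the conjugation is to remove such relations from a given finite family.

\begin{lemma}\label{lem:harm}
Let $k_0\in\N$ and $\delta>0$. There are a continuous $u:\T\to\R$ and finite sets $M_k\subset\Z$, $1\le k\le k_0$, such that the sets $\frac1kM_k$ are pairwise disjoint and each $e(ku)$ is within $\delta$ of a trigonometric polynomial with frequencies in $M_k$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ so small that the first Fourier coefficient of $e(k\eta\cos2\pi t)$ is nonzero for $1\le k\le k_0$. On $\T^J$ put $u_J=\eta\sum_{j\le J}\cos2\pi t_j$. The squared moduli of the Fourier coefficients of $e(ku_J)$ form a product probability on $\Z^J$. For large $J$, the vectors with no coordinate equal to $1$ have total mass less than $\delta^2$. So $e(ku_J)$ is within $\delta$ of a trigonometric polynomial whose frequencies are primitive vectors. For primitive $q$ and $q'$, the equation $k'q=kq'$ forces $k=k'$.

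Now restrict to the closed curve $t\mapsto(Rt,R^2t,\dots,R^Jt)$. These curves equidistribute as $R\to\infty$, so the $L^2$ bounds persist for large $R$. The frequency $q$ becomes $\sum_jq_jR^j$, and for large $R$ none of the finitely many nonzero vectors $k'q-kq'$ is sent to zero.
\end{proof}

In adapted coordinates, call $F(x)e(ly+\kappa\cdot z)$ \emph{elementary} if its mode is active and $F$ is smooth with compact support in an interval on which $\psi'\neq0$.

\begin{lemma}\label{lem:split}
Let $T$ be as in \eqref{eq:adapted}, let $(\phi_c)$ be a separated family with modes $(l_c,\kappa_c)$, and let $\delta>0$. There is a change of coordinates $z\mapsto z-h(x,y)v$ which preserves formula \eqref{eq:adapted} and has the following property. In the new coordinates, each $\phi_c$ is within $\delta$ of a finite sum $\tilde\phi_c$ of elementary functions with $z$-part $\kappa_c$. The modes of all these elementary functions, for all $c$ together, are pairwise non-parallel.
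\end{lemma}

\begin{proof}
Put $k_c=\kappa_c\cdot v\ne0$ and $k_0=\max|k_c|$. Take $u$ and $M_k$ from Lemma \ref{lem:harm}, with a small tolerance, and set $M_{-k}=-M_k$. Partition $\T$, up to a null set, into finitely many measurable cells $I_1,I_2,\dots$. Choose them so that each cell lies in an interval on which $\psi'\ne0$, and each set $\{F_c\ne0\}$ is a union of cells.

Let $R$ be an integer larger than $2|q|$ for all $q\in\bigcup_k M_k$. Let $N>2k_0\max|l_c|$ be an integer with $N\alpha_1\in\Z$. With $\{\cdot\}$ denoting the fractional part, define
\[
h_0(x,y)=u(Ny)+iR\{Ny\}\qquad\text{for }x\in I_i .
\]
Let $h$ be a real trigonometric polynomial in $(x,Ny)$ which is close to $h_0$ in measure. Since $N\alpha_1\in\Z$, the change of coordinates preserves \eqref{eq:adapted}.

In the new coordinates $\phi_c=F_c(x)e(k_ch)e(l_cy+\kappa_c\cdot z)$. So $\phi_c$ is as close as we wish to a linear combination of the functions
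\[
\one_{I_i}(x)F_c(x)\,e\big((l_c+N(q+k_ciR))y+\kappa_c\cdot z\big),\qquad I_i\subset\{F_c\ne0\},\quad q\in M_{k_c}.
\]
Approximating the amplitudes by smooth ones makes these functions elementary.

Suppose the modes belonging to $(c,i,q)$ and $(c',i',q')$ are parallel. Then they agree after division by $k_c$ and $k_{c'}$ respectively. Since $N>|k_{c'}l_c-k_cl_{c'}|$, this gives
\[
q/k_c+iR=q'/k_{c'}+i'R,\qquad (l_c,\kappa_c)/k_c=(l_{c'},\kappa_{c'})/k_{c'} .
\]
The first equation gives $i=i'$, and then $|k_c|=|k_{c'}|$ by Lemma \ref{lem:harm}. By the second, $\phi_c$ and $\phi_{c'}$ have the same mode up to sign. Both amplitudes are nonzero on $I_i$, so $c=c'$, and then $q=q'$.
\end{proof}

The next lemma supplies the new profile.

\begin{lemma}\label{lem:law}
Every absolutely continuous probability $\nu$ on $\T$ is a limit, in total variation, of the laws modulo $1$ of real trigonometric polynomials of mean zero.
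\end{lemma}

\begin{proof}
We may assume that $\nu$ has a smooth positive density. The mean of its lift to $[c,c+1]$ is continuous in $c$ and increases by $1$ when $c$ does. Fix $c$ for which it vanishes. The inverse distribution function $\chi_0:(0,1)\to(c,c+1)$ is smooth, has positive derivative and mean zero, and has law $\nu$ modulo $1$. Its Fej\'er means have mean zero and converge to it in $C^1$ on compact subintervals of $(0,1)$. The change of variables formula then gives convergence of the laws in total variation.
\end{proof}

\subsection{The passage from one twist to the next}

\begin{proposition}\label{prop:passage}
Let $T$ be as in \eqref{eq:adapted}, and let $(\phi_c)$ be a separated family with $z$-parts $\kappa_c$. Let $v'\in\Z^{d-2}\setminus\{0\}$, and let $\nu$ be a probability on $\T$ with bounded density. When $\kappa_c\cdot v'\neq0$, let $P_c$ be the density of the image of $\nu$ under multiplication by $\kappa_c\cdot v'$. Let $g\in L^2_0$, $\varphi\in C(\T^d)$ and $\delta>0$, and let $\mathcal U$ be a neighbourhood of $T$.

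Then for arbitrarily large integers $Q$ there are an integrable $T'\in\mathcal U$, with adapted coordinates $(x',y',z')$ and direction $v'$, and functions $\phi_c'$ with the following properties.
\begin{enumerate}
\item[(a)] $\|\phi_c'-\phi_c\|<\delta$, and $\phi'_c$ is a finite sum of monomials with $z'$-part $\kappa_c$. The modes of all these monomials, for all $c$ together, are pairwise non-parallel.
\item[(b)] If $\kappa_c\cdot v'\ne0$, then $\|\rho'_{\phi'_c}-\rho_{\phi_c}\,P_c(Q\,\cdot)\|_1<\delta$.
\item[(c)] The projection of $g$ to the functions of $x'$ has norm less than $\delta$.
\item[(d)] If $v'=v$, every $T'$-invariant probability $\eta$ satisfies $|\int\varphi\,d\eta-\int\varphi\,d\mu|<\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We make four choices in the following order.
\begin{enumerate}
\item Apply Lemma \ref{lem:split} with a small tolerance, and keep the name $(x,y,z)$ for the resulting coordinates.
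\item By Lemma \ref{lem:law}, take a real trigonometric polynomial $\chi$ of mean zero whose law modulo $1$ is close to $\nu$.
\item Take a large integer $D$ with $D\alpha_1\in\Z$, and put $\beta=(D^{-2},\dots,D^{-(d-1)})\in\Q^{d-2}$.
\item Take a large integer $Q$ with $Q\alpha_1\in\Z$ and $Q\alpha_2\in\Z^{d-2}$.
\end{enumerate}

\emph{The map and its convergence.} Let $\Psi$ be a periodic primitive of $\psi$. Define the coordinates
\[
x'=x-Dy,\qquad y'=y,\qquad z'=z-Q\Psi(x)v,
\]
and in them the integrable map
\[
T'(x',y',z')=\Big(x',\ y'+\alpha_1+\frac1{DQ},\ z'+\alpha_2+\frac\beta Q+\frac{\chi(x')}Qv'\Big).
\]
In the coordinates $(x,y,z)$, which do not depend on $Q$, it adds $1/Q$ to $x$, adds $\alpha_1+1/(DQ)$ to $y$, and adds
\begin{equation}\label{eq:drift}
\alpha_2+\frac\beta Q+Q\Big(\Psi\big(x+\tfrac1Q\big)-\Psi(x)\Big)v+\frac{\chi(x-Dy)}Qv'
\end{equation}
to $z$. As $Q\to\infty$, this map and its inverse converge to $T$ and $T^{-1}$ locally uniformly on $\C^d/\Z^d$. So $T'\in\mathcal U$ for large $Q$.

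\emph{Proof of (a).} Let $\phi=F(x)e(ly+\kappa\cdot z)$ be one of the elementary functions, and put $k=\kappa\cdot v$. Then
\begin{equation}\label{eq:expand}
\phi=\sum_{K\in\Z}t_K\,e\big(Kx'+(l+KD)y'+\kappa\cdot z'\big),\qquad t_K=\int F(x)\,e\big(Qk\Psi(x)-Kx\big)\,dx .
\end{equation}
Suppose that two of the resulting modes, $(l+KD,\kappa)$ and $(l^*+K^*D,\kappa^*)$, are parallel, and put $k^*=\kappa^*\cdot v$. Then $k^*\kappa=k\kappa^*$ and $k^*l-kl^*=D(kK^*-k^*K)$. If $D$ is large, both sides of the last equation vanish. So $(l,\kappa)$ and $(l^*,\kappa^*)$ are parallel. They therefore belong to the same elementary function, and $K=K^*$. Once $Q$ is fixed, we obtain $\phi'_c$ from $\tilde\phi_c$ by truncating the series \eqref{eq:expand} with a small error.

\emph{Proof of (b).} Keep $\phi$ as above and assume $k'=\kappa\cdot v'\ne0$. Put $\omega_0=l\alpha_1+\kappa\cdot\alpha_2$. Let $\tilde\rho\in C_c^\infty(\R)$ be the density of the image of $|F|^2dx$ under $k\psi$. Then
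\[
\rho_\phi(\omega)=\sum_{j\in\Z}\tilde\rho(\omega-\omega_0+j).
\]
The phase $k\Psi(x)-(K/Q)x$ has at most one critical point in the interval supporting $F$, and it is nondegenerate. By stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Ho}, $Q|t_K|^2-\tilde\rho(K/Q)\to0$ uniformly for bounded $K/Q$. Since $\sum_K|t_K|^2=\int\tilde\rho$, the remaining terms have total mass $o(1)$. Thus
\begin{equation}\label{eq:stat}
\sum_K\big|\,|t_K|^2-Q^{-1}\tilde\rho(K/Q)\big|\longrightarrow0 .
\end{equation}

The terms of \eqref{eq:expand} lie in distinct modes. On the $K$-th of them, $T'$ acts with the frequency
\[
\omega_0+\frac{K+Y(x')}Q\pmod1,\qquad Y=\frac lD+\kappa\cdot\beta+k'\chi .
\]
Let $p$ be the compactly supported density of the law of $Y$ on $\R$. Let $P^*=\sum_Kp(\,\cdot-K)$ be the density of $Y$ modulo $1$. Then $\rho'_\phi$ is obtained by translating by $\omega_0$ and periodizing the function
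\[
u\longmapsto Q\sum_K|t_K|^2\,p(Qu-K).
\]
The $L^1(\R)$ distance from this function to $\tilde\rho(u)P^*(Qu)$ is at most the sum in \eqref{eq:stat} plus
\[
\sum_K\int|\tilde\rho(K/Q)-\tilde\rho(u)|\,p(Qu-K)\,du .
\]
The last sum has $O(Q)$ nonzero terms, each of size $O(Q^{-2})$. Since $Q\omega_0\in\Z$, we conclude that
\[
\|\rho'_\phi-\rho_\phi\,P^*(Q\,\cdot)\|_1\longrightarrow0\qquad(Q\to\infty).
\]

By the choice of $\chi$ and then of $D$, the norm $\|P^*-P_c\|_1$ is as small as we wish. The density $\rho_\phi$ is bounded and was fixed before $\chi$, so we may replace $P^*$ by $P_c$. Summing over the elementary functions gives (b) with $\tilde\phi_c$ in place of both $\phi_c$ and $\phi_c'$. The bound \eqref{eq:TV} and the inequality $\|P_c\|_\infty\le\|d\nu/d\lambda\|_\infty$ now give (b).

\emph{Proof of (c).} The squared norm in question is $\sum_{j\ne0}|\hat g(j,-jD,0)|^2$, with Fourier coefficients taken in the coordinates $(x,y,z)$. It tends to zero as $D\to\infty$.

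\emph{Proof of (d).} We may assume that $\varphi$ is a trigonometric polynomial in $(x,y,z)$. Take $D$ so large that $j+l/D+\kappa\cdot\beta\ne0$ for each of its nonzero frequencies $(j,l,\kappa)$. Let $\eta$ be a limit of $T'$-invariant probabilities as $Q\to\infty$. It is $T$-invariant, and it suffices to show that $\int\varphi\,d\eta=\int\varphi\,d\mu$.

Let $\xi=e(jx+ly+\kappa\cdot z)$. If $\kappa\cdot v=0$, then by \eqref{eq:drift} $\xi$ is an eigenfunction of $T'$ with eigenvalue
\[
e\big(l\alpha_1+\kappa\cdot\alpha_2+(j+l/D+\kappa\cdot\beta)/Q\big).
\]
If $j+l/D+\kappa\cdot\beta\ne0$, this differs from $1$ for large $Q$, and so $\int\xi\,d\eta=0$. In particular $x$ is uniformly distributed under $\eta$.

If $\kappa\cdot v\ne0$, then $\xi\circ T=e(\omega_{(l,\kappa)}(x))\,\xi$, and the factor equals $1$ for only finitely many $x$. The Birkhoff averages of $\xi$ under $T$ thus tend to zero $\eta$-almost everywhere. Again $\int\xi\,d\eta=0$.
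\end{proof}

With $\chi=0$, the map in this proof is a conjugate of a translation. So integrable maps belong to $\mathcal A$. Conversely, a rational translation fixes a primitive character, which we may take as the coordinate $x$. It is therefore a limit of integrable maps. Hence \emph{the integrable maps are dense in $\mathcal A$.}

\section{Separation of spectra}\label{sec:sep}

\subsection{Description of the required combinatorics}

Proposition \ref{prop:passage} multiplies spectral densities by images of one measure $\nu$ under various integers. We now show that these images can be prescribed independently when the integers are far from commensurable.

\begin{lemma}\label{lem:random}
Given $r\in\N$, $C\ge1$ and $\delta>0$, there is $L\ge2$ with the following property. Let $p_1,\dots,p_r$ be probability densities on $[0,1]$ bounded by $C$. Let $k_1,\dots,k_r$ be nonzero integers such that each $k_{s'}/k_s$ with $s\ne s'$ has denominator at least $L$ in lowest terms. Then there are a measurable $\tau:\T\to[0,1]$ and a probability $\nu$ with bounded density such that the density $P_s$ of the image of $\nu$ under multiplication by $k_s$ satisfies
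\[
\|P_s-p_s\circ\tau\|_1<\delta\qquad(1\le s\le r).
\]
\end{lemma}

\begin{proof}
Divide $\T$ into $M$ equal arcs. Let $\tau$ be constant on each arc, with independent values uniformly distributed in $[0,1]$. Put
\[
W(t)=\prod_sp_s(\tau(k_st)),\qquad W_s(t)=\prod_{s'\ne s}p_{s'}(\tau(k_{s'}t)).
\]
The image of $W\,dt$ under multiplication by $k_s$ has density $(p_s\circ\tau)V_s$, where $V_s(k_st)$ is the average of $W_s(t+j/k_s)$ over $j$ modulo $k_s$. We have
\[
\|V_s-1\|^2=\frac1{|k_s|}\sum_{j\bmod k_s}\int\big(W_s(t)-1\big)\big(W_s(t+j/k_s)-1\big)\,dt .
\]

Call $j$ good if $jk_{s'}/k_s\notin\Z$ for all $s'\ne s$. The proportion of other $j$ is at most $r/L$. The integers $k_{s'}$ are distinct. So for good $j$ and almost every $t$, the $2(r-1)$ points $k_{s'}t$ and $k_{s'}(t+j/k_s)$ with $s'\ne s$ are distinct. For large $M$ they lie in distinct arcs. Then $W_s(t)$ and $W_s(t+j/k_s)$ are independent with mean $1$. By dominated convergence,
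\[
\limsup_{M\to\infty}\ \mathbb E\sum_s\|V_s-1\|^2\le r^2C^{2r}/L .
\]
Also $\mathbb E\,|\int p_s\circ\tau-1|^2\le C^2/M$.

Let $\eta>0$. Choose $L$ in terms of $r$, $C$ and $\eta$, and then $M$ large. There is a realization of $\tau$ with $\|V_s-1\|<\eta$ and $|\int p_s\circ\tau-1|<\eta$ for all $s$. For it, $\int W=1+O(C\eta)$. The measure $\nu=W\,dt/\int W$ satisfies $\|P_s-p_s\circ\tau\|_1=O(C\eta)$, and we take $\eta$ small.
\end{proof}

\subsection{Realization by two passages}

\begin{proposition}\label{prop:sep}
Let $T$ be integrable, let $(\phi_c)$ be a separated family, and let $B_c\subset[0,1]$ be intervals of positive length. Let $\delta>0$, and let $\mathcal U$ be a neighbourhood of $T$. There are an integrable $T'\in\mathcal U$, a measurable $\tau:\T\to[0,1]$ and disjointly carried functions $\phi_c'$ such that
\[
\|\phi_c'-\phi_c\|<\delta,\qquad \rho'_{\phi'_c}=\rho_{\phi_c}\,\frac{\one_{B_c}\circ\tau}{|B_c|},\qquad\lambda(\tau^{-1}B_c)<2|B_c| .
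\]
\end{proposition}

\begin{proof}
Put $p_c=\one_{B_c}/|B_c|$ and $C=\max_c1/|B_c|$. Let $\delta_1>0$ be small. By Lemma \ref{lem:correct}, it suffices to obtain the required densities up to an error $O(\delta_1)$ in $L^1$, with a constant depending only on $C$ and the norms $\|\phi_c\|$.

Apply Proposition \ref{prop:passage} with $v'=v$ and $\nu=\lambda$, so that $P_c=1$. We obtain an integrable $T_1\in\mathcal U$ and functions $\phi^1_c=\sum_{s\in\mathcal S_c}\xi_s$. They are within $\delta_1$ of $\phi_c$, and their densities are within $\delta_1$ of $\rho_{\phi_c}$. The monomials $\xi_s$ have active and pairwise non-parallel modes $n_s$. Let $r$ be their total number, and take $L$ from Lemma \ref{lem:random} for $(r,C,\delta_1)$.

Now perturb the direction of $T_1$ within $\R^{d-1}$. Near its present value, the ratios $(n_{s'}\cdot v)/(n_s\cdot v)$ are bounded. Since the modes are non-parallel, the directions for which one of these ratios is a fraction of denominator less than $L$ lie locally in finitely many hyperplanes. Choose a rational direction outside them, so close to the old one that the properties above persist. In coordinates adapted to it, the integers $k_s=n_s\cdot v$ satisfy the hypothesis of Lemma \ref{lem:random}. That lemma, with $p_s=p_c$ for $s\in\mathcal S_c$, provides $\tau_0$, $\nu$ and densities $P_s$.

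Apply Proposition \ref{prop:passage} again, to the separated family $(\xi_s)$, with $v'=v$, this $\nu$ and the tolerance $\delta_1/r$. By \eqref{eq:fejer} we can take $Q$ so large that
\[
\big\|\rho_{\xi_s}\cdot(P_s-p_c\circ\tau_0)(Q\,\cdot)\big\|_1<\delta_1\|\xi_s\|^2\qquad(s\in\mathcal S_c).
\]
Put $\tau(\omega)=\tau_0(Q\omega)$ and $\phi'_c=\sum_{s\in\mathcal S_c}\xi_s'$. These functions are disjointly carried, $\|\phi_c'-\phi_c\|<2\delta_1$, and
\[
\|\rho'_{\phi'_c}-\rho_{\phi_c}\,p_c\circ\tau\|_1\le\delta_1+\delta_1\|\phi_c^1\|^2+C\delta_1 .
\]
Finally, $\int p_c\circ\tau=\int p_c\circ\tau_0<1+\delta_1<2$.
\end{proof}

\section{Moving the spectrum into a prescribed set}\label{sec:move}

In this section $d\ge4$, and $A\subset\T$ is essentially dense.

\subsection{Some measure theory}

The following lemma is a variant of Steinhaus' theorem.

\begin{lemma}\label{lem:pattern}
Let $n_1,\dots,n_r\in\Z^{d-1}$ be nonzero and pairwise non-parallel. The set of $\alpha\in\R^{d-1}$ for which every $n_j\cdot\alpha$ is a density point of $A$ modulo $1$ is dense.
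\end{lemma}

\begin{proof}
Replace $A$ by its set of density points. Let $\zeta\ge0$ be a nonzero continuous function with compact support. We show by induction on $r$ that $\int\zeta(\alpha)\prod_{j\le r}\one_A(n_j\cdot\alpha)\,d\alpha>0$. The case $r=0$ is trivial. Put
\[
G(t)=\int_{\{n_r\cdot\alpha=t\}}\zeta(\alpha)\prod_{j<r}\one_A(n_j\cdot\alpha),
\]
where we integrate against Lebesgue measure on the hyperplane. Each form $n_j$ with $j<r$ is nonconstant on these hyperplanes. So replacing $\one_A$ by a continuous $h:\T\to[0,1]$ changes $G$ by $O(\|\one_A-h\|_1)$, uniformly in $t$. Hence $G$ is continuous. By the induction hypothesis it is positive on some interval. That interval meets $A$ in positive measure, so $\int G\,\one_A>0$.
\end{proof}

\subsection{Switching off one mode at a time}

\begin{proposition}\label{prop:move}
Let $T$ be integrable, let $(\phi_c)_{c\in\mathcal C}$ be a separated family, and let $\mathcal C_0\subset\mathcal C$. Let $\delta>0$, and let $\mathcal U$ be a neighbourhood of $T$. There are an integrable $T'\in\mathcal U$ and disjointly carried functions $\phi_c'$ such that $\|\phi_c'-\phi_c\|<\delta$ and
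\[
\|\rho'_{\phi_c'}-\rho_{\phi_c}\|_1<\delta\quad(c\notin\mathcal C_0),\qquad\qquad\sigma'_{\phi_c'}(\T\setminus A)<\delta\quad(c\in\mathcal C_0).
\]
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:passage} with $v'=v$ and $\nu=\lambda$. Up to small errors in norm and in density, this replaces each $\phi_c$ by a sum of monomials $\xi_s$. Their modes $n_s$ are active and pairwise non-parallel. Since spectral measures add, it suffices to prove the proposition for the family $(\xi_s)$.

Let $v\in\Z^{d-1}$ be the current direction. The vectors $(n_s\cdot v)n_{s'}-(n_{s'}\cdot v)n_s$ with $s\ne s'$ are nonzero. Choose an integer vector $v^*$ orthogonal to none of them. As $d\ge4$, some rational hyperplane of $\R^{d-1}$ contains both $v$ and $v^*$. We take it as the $z$-space. Then the $z$-parts $\kappa_s$ of the modes $n_s$ are themselves pairwise non-parallel.

\medskip
\noindent\emph{Claim.} Let $T$ be integrable in adapted coordinates, and suppose that each $\zeta_s$ is carried by finitely many active modes with $z$-part $\kappa_s$. Fix an index $s_0$. After an arbitrarily small perturbation of $T$ and of the $\zeta_s$, the same hypothesis holds in new adapted coordinates. Moreover, the densities of the $\zeta_s$ with $s\ne s_0$ change arbitrarily little in $L^1$, and $\sigma_{\zeta_{s_0}}(\T\setminus A)$ becomes arbitrarily small.

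\medskip
The proposition follows by applying the claim once for each monomial coming from $\mathcal C_0$. The number of applications is fixed in advance, and later ones nearly preserve the densities produced by earlier ones.

To prove the claim, choose $v'\in\Z^{d-2}\setminus\{0\}$ with
\[
\kappa_{s_0}\cdot v'=0,\qquad\kappa_s\cdot v'\ne0\quad(s\ne s_0).
\]
This is possible because the $\kappa_s$ are pairwise non-parallel. The components of the $\zeta_s$ in the various modes form a separated family. Apply Proposition \ref{prop:passage} to it with this $v'$ and with $\nu=\lambda$. For $s\ne s_0$, the new function $\zeta'_s$ is carried by active modes and has nearly the old density. The function $\zeta'_{s_0}$ is a finite sum of monomials whose modes are inactive and pairwise non-parallel. Let $\mathcal N$ be the set of these modes.

Let $\alpha'$ and $\psi_1$ be the translation vector and the profile of the new twist. We perturb it three times, keeping its coordinates.
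\begin{enumerate}
\item By Lemma \ref{lem:pattern}, move $\alpha'$ slightly so that $n\cdot\alpha'$ is a density point of $A$ for every $n\in\mathcal N$.
\item Replace $v'$ by $v'+\eta v$, where $v$ is the direction before the passage and $\eta\ne0$ is a small rational number. Each $n\in\mathcal N$ becomes active, with frequency
\[
n\cdot\alpha'+\eta\,(\kappa_{s_0}\cdot v)\,\psi_1(x').
\]
The law of $\psi_1$ is absolutely continuous and compactly supported, and $n\cdot\alpha'$ is a density point of $A$. So the mass that $\sigma_{\zeta'_{s_0}}$ gives to $\T\setminus A$ tends to zero with $\eta$.
\item With $\eta$ fixed, move $\alpha'$ to a nearby rational vector. All the modes involved are now active, so all densities change arbitrarily little.
\end{enumerate}
Each of the three perturbations is arbitrarily small in $\mathcal E$ and changes the densities of the $\zeta_s'$ with $s\ne s_0$ arbitrarily little. The direction stays in the $z'$-space. This proves the claim.
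\end{proof}

\section{Diffeomorphisms with a prescribed absolutely continuous spectrum}

Fix an even measurable $m:\T\to\{0,1,\dots,\infty\}$, and put
\[
A_i=\{\omega\in(0,\tfrac12):m(\omega)\ge i\},\qquad A=A_1\cup(-A_1).
\]
A \emph{frame} for an integrable map is a finite or infinite sequence of disjointly carried functions $f_1,f_2,\dots$ with $\rho_{f_i}=\one_{A_i}$. By the proof of Lemma \ref{lem:correct}, every integrable map has frames, and every finite frame extends to an infinite one. We write $Z$ for the closed span of all the functions $U_T^tf_i$ and $U_T^t\bar f_i$.

\subsection{Decomposition into packets}

\begin{lemma}\label{lem:packets}
Let $f_1,\dots,f_r$ be a frame, and let $g$ be real and carried by finitely many active modes. Put $g^+=\Pi_{(0,1/2)}g$, so that $g=2\operatorname{Re}g^+$. For every $\delta>0$ there are a separated family $(\phi_c)_{c\in\mathcal C}$, a partition $\mathcal C=\mathcal C_0\cup\dots\cup\mathcal C_r$, and sets $\Omega_c\subset(0,\frac12)$, any two of them equal or disjoint, with the following properties.
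\begin{enumerate}
\item $\rho_{\phi_c}=\one_{\Omega_c}$. For $c\in\mathcal C_i$ with $i\ge1$ we have $\Omega_c\subset A_i$, and for $c\in\mathcal C_0$ we have $\Omega_c\cap A=\emptyset$.
\item There are numbers $a_c\ne0$, for $c\notin\mathcal C_0$, such that for $1\le i\le r$
\[
\Big\|f_i-\sum_{c\in\mathcal C_i}a_c\phi_c\Big\|<\delta,\qquad\sum_{c\in\mathcal C_i}|a_c|^2\one_{\Omega_c}\le1 .
\]
\item The orthogonal projection $\sum_cb_c\phi_c$ of $g^+$ to the span of the family is within $\delta$ of $g^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each of the finitely many modes $n$ involved, cut $\{x:\omega_n(x)\in(0,\frac12)\}$ into finitely many intervals $I$ on which $\omega_n$ is strictly monotone. A change of variables identifies $L^2(I)\,e(n\cdot w)$ with $L^2(\omega_n(I),\lambda)$, and turns $U_T$ into multiplication by $e(\omega)$.

Take a finite partition of $(0,\frac12)$ which refines the sets $\omega_n(I)$ and $A_1,\dots,A_r$. Let $c$ range over the triples $(n,I,\Omega)$, where $\Omega\subset\omega_n(I)$ is an atom of positive measure. Let $\phi_c$ be the function corresponding to $\one_\Omega$. The family is separated, because $\omega_{-n}=-\omega_n$. If the partition is fine, the orthogonal projections of $f_i$ and $g^+$ to its span are close to $f_i$ and $g^+$.

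The coefficient of $\phi_c$ in the projection of $f_i$ is an average over $\Omega_c$. It vanishes unless $\Omega_c\subset A_i$, and for each $c$ it is nonzero for at most one $i$. If it is nonzero, call it $a_c$ and put $c$ in $\mathcal C_i$. By the Cauchy--Schwarz inequality, the sum of $|a_c|^2$ over the $c\in\mathcal C_i$ with $\Omega_c=\Omega$ is at most the average of $\rho_{f_i}$ over $\Omega$. This average is at most $1$.

Finally, shrink all the $a_c$ slightly. Put the remaining $c$ with $\Omega_c\subset A_1$ in $\mathcal C_1$, with very small nonzero coefficients. The other indices form $\mathcal C_0$.
\end{proof}

\subsection{The inductive step}

\begin{proposition}\label{prop:step}
Let $T$ be integrable with a frame $f_1,\dots,f_r$, let $g\in L^2_0$ be real, and let $\e>0$. Each of the following can be achieved by an integrable $T'$ arbitrarily close to $T$, with a frame $f_1',\dots,f_r'$ arbitrarily close to the given one.
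\begin{enumerate}
\item[(1)] The function $g$ is within $\e$ of a real function carried by finitely many active modes of $T'$. Moreover, for a given $\varphi\in C(\T^d)$, every $T'$-invariant probability $\eta$ satisfies $|\int\varphi\,d\eta-\int\varphi\,d\mu|<\e$.
\item[(2)] Assume that $g$ is carried by finitely many active modes of $T$, that $d\ge4$, and that $A$ is essentially dense. Then $g$ is within $\e$ of a real $g'$, carried by finitely many active modes of $T'$, with $\|\Pi'_{\T\setminus A}g'\|<\e$.
\item[(3)] Assume that $g$ is carried by finitely many active modes of $T$. Then $\|g-h-g_0\|<\e$, where $h$ lies in the space $Z'$ of the new frame, $\sigma'_{g_0}$ is concentrated on a set of measure less than $\e$, and $\|g_0\|\le2\|\Pi_{\T\setminus A}g\|+\e$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The nonzero components of the $f_i$ in the various modes form a separated family, because their frequencies lie in $(0,\frac12)$. Apply Proposition \ref{prop:passage} to it with $v'=v$ and $\nu=\lambda$. By (c), $g$ is close to a real function carried by finitely many nonzero modes. A small generic rational perturbation of the direction makes all these modes active. Property (d) persists, since limits of invariant measures are invariant for the limit map. By (a) and (b), the $f_i$ are close to disjointly carried functions with densities close to $\one_{A_i}$. Lemma \ref{lem:correct} turns these into a frame.

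(2) Apply Lemma \ref{lem:packets} with a small $\delta$. Then apply Proposition \ref{prop:move} with a tolerance that is small compared with the resulting data. For $c\notin\mathcal C_0$ we have $\Omega_c\subset A$. So \emph{every} $\phi_c'$ has very little spectral mass outside $A$, and $g'=2\operatorname{Re}\sum_cb_c\phi_c'$ is as required.

The functions $\sum_{c\in\mathcal C_i}a_c\phi_c'$ are disjointly carried and within $2\delta$ of $f_i$. Their densities are close to $\sum_{c\in\mathcal C_i}|a_c|^2\one_{\Omega_c}$, which is within $O(\delta)$ of $\one_{A_i}$ by \eqref{eq:TV}. Lemma \ref{lem:correct} again gives a frame.

(3) Apply Lemma \ref{lem:packets} with a small $\delta$. For $c\notin\mathcal C_0$ choose intervals $B_c\subset[0,1]$ of length $|a_c|^2$. By the second property in that lemma, we can make two of them disjoint whenever their indices lie in the same $\mathcal C_i$ and have the same set $\Omega_c$. For $c\in\mathcal C_0$ put $B_c=[0,\delta]$.

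Apply Proposition \ref{prop:sep} with a tolerance that is small compared with these data. Then $\phi_c'$ has density $\one_{E_c}/|B_c|$, where $E_c=\Omega_c\cap\tau^{-1}B_c$. For fixed $i\ge1$, the sets $E_c$ with $c\in\mathcal C_i$ are disjoint subsets of $A_i$. So the density of $\tilde f_i=\sum_{c\in\mathcal C_i}a_c\phi_c'$ is the indicator function of their union. Also $\|\tilde f_i-f_i\|<2\delta$, and therefore
\[
\|\one_{A_i}-\rho'_{\tilde f_i}\|_1=\|f_i\|^2-\|\tilde f_i\|^2=O(\delta).
\]
Lemma \ref{lem:correct} gives a frame with $\|f_i'-f_i\|=O(\sqrt\delta)$ and $\Pi'_{E_c}f_i'=a_c\phi'_c$ for $c\in\mathcal C_i$. Since $a_c\ne0$, we get $\phi_c'\in Z'$ for all $c\notin\mathcal C_0$. Put
\[
h=2\operatorname{Re}\sum_{c\notin\mathcal C_0}b_c\phi_c',\qquad g_0=2\operatorname{Re}\sum_{c\in\mathcal C_0}b_c\phi_c' .
\]
Then $h\in Z'$ and $\|g-h-g_0\|=O(\delta)$. If $\mathcal C_0$ is empty, then $g_0=0$. Otherwise $\sigma'_{g_0}$ is concentrated on $\tau^{-1}[0,\delta]$ and its reflection, a set of measure less than $4\delta$. Finally, $\sum_{c\in\mathcal C_0}b_c\phi_c$ is an orthogonal projection of $\Pi_{\T\setminus A}g$, which gives the bound on $\|g_0\|$.
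\end{proof}

\subsection{Proof of Theorems \ref{thmA} and \ref{thmB}}

Let $\mathcal Y$ be the closure, in the product space $\mathcal E\times(L^2_0)^{\N}$, of the set of integrable maps with infinite frames. It is completely metrizable. At each of its points,
\[
\langle U_T^tf_i,f_j\rangle=\delta_{ij}\int_{A_i}e(t\omega)\,d\omega\qquad(t\in\Z,\ i,j\in\N),
\]
because these equations define a closed set. The spectral measures of the $\bar f_i$ live on $(\frac12,1)$. So the cyclic subspaces of all the $f_i$ and $\bar f_i$ are mutually orthogonal. Hence $U_T|_Z$ is absolutely continuous with multiplicity function $m$.

For real $g\in L^2_0$, $\varphi\in C(\T^d)$ and $\e>0$, consider the following conditions on a point of $\mathcal Y$.
\begin{enumerate}
\item[(U)] Every $T$-invariant probability $\eta$ satisfies $|\int\varphi\,d\eta-\int\varphi\,d\mu|<\e$.
\item[(W)] Every atom of $\sigma_g$ has mass less than $\e$.
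\item[(S)] There are $h\in Z$ and an open $O\subset\T$ with $\lambda(O)<\e$ and $\sigma_{g-h}(\T\setminus O)<\e$.
\item[(Z)] $\operatorname{dist}(g,Z)<\e$.
\end{enumerate}

All four conditions are open. For (U) this holds because limits of invariant measures are invariant. In (S) and (Z) we may approximate $g$ using finite combinations of the $U_T^tf_i$ and $U_T^t\bar f_i$, which depend continuously on the point. Spectral measures vary continuously in the weak-$*$ topology. In that topology the mass of a closed set and the mass of the largest atom are upper semicontinuous.

A basic neighbourhood in $\mathcal Y$ restricts only finitely many $f_i$. So to prove density we may truncate a frame, apply Proposition \ref{prop:step}, and extend the new frame. Part (1) shows that (U) and (W) are dense. Part (1) followed by part (3) shows that (S) is dense. Condition (Z) is dense in two cases.
\begin{itemize}
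\item If $m\ge1$ almost everywhere, use (1) and then (3). Here $\Pi_{\T\setminus A}$ vanishes on the active modes.
\item If $d\ge4$ and $A$ is essentially dense, use (1), then (2), then (3).
\end{itemize}

Let $g$ and $\varphi$ range over countable dense sets, and let $\e$ range over the numbers $1/j$. By Baire's theorem, a dense set of points of $\mathcal Y$ satisfies all the conditions (U), (W) and (S). In the two cases just listed it satisfies all the conditions (Z) as well. The corresponding maps $T$ are dense in $\mathcal A$.

By (U), such a map is uniquely ergodic. Since $\mu$ has full support, it is minimal. By (W) it is weakly mixing. Let $g^\perp$ be the projection of $g$ to $Z^\perp$. As $Z$ reduces $U_T$, we have $\sigma_{g^\perp}\le\sigma_{g-h}$ for all $h\in Z$. So (S) shows that $\sigma_{g^\perp}$ is singular, and $Z$ is exactly the absolutely continuous subspace. When the conditions (Z) hold, $Z=L^2_0$. This proves Theorem \ref{thmB} and the implication $3\Rightarrow2$ of Theorem \ref{thmA}.

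The implication $2\Rightarrow1$ is trivial, and $1\Rightarrow3$ is classical (see \cite{KL}). Indeed, complex conjugation commutes with the Koopman operator and reflects spectral measures, so $m$ is even. An automorphism with continuous spectrum on $L^2_0\ne\{0\}$ is aperiodic. Rokhlin's lemma then provides approximate eigenfunctions for every point of the circle. So the spectrum is the whole circle, and $\{m\ge1\}$ is essentially dense. \qed

\section{Future work}

\subsection{Lower dimensions}

We have not proved Theorem \ref{thmA} for $d=3$ unless $m\ge1$ almost everywhere. The proof of Proposition \ref{prop:move} needs two independent twist directions that both commute with the conjugation of a passage, and in dimension three there is only one. Our method says nothing about $\T^2$, where a passage has no spare coordinate on which the next twist could depend.

\subsection{Singular spectra}

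Theorem \ref{thmB} does not prescribe the singular part. Symmetry and full support are not sufficient for singular spectral types, even in abstract ergodic theory (see \cite{KL}). It would be interesting to find a natural class of singular measures for which the analogues of Propositions \ref{prop:sep} and \ref{prop:move} hold.

\end{document}
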